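\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathscr X}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{The fourth moment of quadratic $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove an unconditional asymptotic formula for the fourth moment of the central values of quadratic Hecke $L$-functions over an arbitrary number field. It confirms ten of the eleven predicted main terms. The error is $O(X)$ with a smooth weight, and $O(X(\log\log X)^{20})$ without one. We also evaluate the second moment of the quadratic twists of any cuspidal representation of $\mathrm{PGL}_2$ over any number field, and of their central derivatives. The proof estimates a multiple Dirichlet series of type $D_4^{(1)}$ on the boundary of its known domain of continuation.
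\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we evaluate the fourth moment of quadratic $L$-functions over every number field $K$. The argument applies to any product of two $L$-functions of degree two attached to $\mathrm{PGL}_2$ which are either cuspidal or equal to $\zeta_K^2$. It therefore also gives the second moment of the quadratic twists of a cusp form.

We first describe the background. The fourth moment is governed by the series
\[
\sum_{\chi}\frac{L(\frac12+s_1,\chi)\cdots L(\frac12+s_4,\chi)}{\mathrm N(\chi)^{w}},
\]
where $\chi$ runs over the quadratic idele class characters of $K$, and $\mathrm N(\chi)$ is the norm of the conductor. After suitable terms are added for the imprimitive characters, this becomes a \emph{Weyl group multiple Dirichlet series} of affine type $D_4^{(1)}$; see \cite{DGH,BD}. Its infinite group of functional equations preserves $\delta=s_1+\cdots+s_4+2w-1$.

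Over $\mathbb F_q(x)$, Diaconu, Pa\c sol and Popa \cite{DPP} continued this series to $\Re\delta>0$. They deduced an asymptotic formula for a weighted fourth moment, and predicted that it has an analogue over each global field. Their proof rests on an additional symmetry which moves the parameter $q$, and no counterpart of it is known for number fields. There the functional equations and the quadratic large sieve \cite{HB,GL} reach only the half-space $\Re\delta>1$. The point $s=0$, $w=1$, which governs the moment, lies on its boundary.

For $K=\Q$, the leading term of the fourth moment was found under the generalized Riemann hypothesis by Shen \cite{Sh}, following Soundararajan and Young \cite{SY}. Building on the work of Li \cite{Li}, Shen and Stucky \cite{SS} removed the hypothesis. They obtained four main terms for the smoothed moment, with error $O(X(\log X)^{6+\eps})$. Gao \cite{Gao} treated $\Q(i)$ conditionally. For the unweighted moment over $\mathbb F_q(x)$, see Florea \cite{Fl} and, for large $q$, \cite{BDPW,MPPRW}. For number fields other than $\Q$ we know of no unconditional asymptotic formula, even for the leading term.

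Our main result is the following. Here $\rho_K$ is the residue of $\zeta_K$ at $1$, $r_2$ is the number of complex places, and $L$-functions include all finite Euler factors.

\begin{thm}\label{T1}--- For every number field $K$ there is a polynomial $P_K$ of degree $10$ such that
\[
\sum_{\mathrm N(\chi)\le X}L(\tfrac12,\chi)^4=XP_K(\log X)+O_K\big(X(\log\log X)^{20}\big).
\]
It is the polynomial given by the recipe of \cite{CFKRS}, and its leading coefficient is
\[
\frac{\rho_K^{11}}{2^{r_2}}\prod_{j=1}^4\frac{j!}{(2j)!}\;\prod_p\Big(1-\frac1{|p|}\Big)^{11}
\bigg(\frac{(1-|p|^{-1/2})^{-4}+(1+|p|^{-1/2})^{-4}}2+\frac1{|p|}\bigg).
\]
If the cutoff is replaced by a fixed weight in $C_c^\infty(0,\infty)$, the corresponding formula holds with error $O(X)$.
\end{thm}

For cusp forms we have the following companion.

\begin{thm}\label{T2}--- Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_K)$. Write $\sum^{\pm}$ for a sum over those quadratic $\chi$ for which $\pi\otimes\chi$ has root number $\pm1$. Then
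\begin{align*}
\sideset{}{^+}\sum_{\mathrm N(\chi)\le X}L(\tfrac12,\pi\otimes\chi)^2&=c_\pi X\log X+O_\pi\big(X(\log\log X)^4\big),\\
\sideset{}{^-}\sum_{\mathrm N(\chi)\le X}L'(\tfrac12,\pi\otimes\chi)^2&=XP_\pi(\log X)+O_\pi\big(X(\log\log X)^6\big).
\end{align*}
If the sign $+$ occurs, then $c_\pi>0$. If the sign $-$ occurs, then $P_\pi$ is a cubic polynomial with positive leading coefficient. With a fixed smooth weight both errors are $O(X)$.
\end{thm}

\begin{rem}
For holomorphic forms over $\Q$, the smoothed form of the first asymptotic is Li's theorem \cite{Li}; see \cite{KMSS,JST} for derivatives. Theorem \ref{T2} does not assume the Ramanujan conjecture. It applies to Maass forms, to Hilbert and Bianchi forms, and to elliptic curves attached to such forms.
\end{rem}

Both theorems are deduced from Theorem \ref{main}, a formula for shifted moments in which $\chi$ may be prescribed at finitely many places.

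Here is an outline of the proof. Rather than estimating Dirichlet polynomials one at a time, we estimate the inverse Mellin transform of
\[
s_1s_2(s_1^2-s_2^2)\,L(\tfrac12+s_1,\chi)L(\tfrac12+s_2,\chi).
\]
The polynomial is the Weyl denominator of $\mathrm{Sp}_4$. In the random matrix model such a transform is an irreducible character of the symplectic group (cf.\ \cite{BG}), so its mean square ought to be bounded. This is what we prove in Theorem \ref{LB}.

We use Li's idea of inflating the family by squares of primes. The sum over the inflated family is transformed by a functional equation in $w$, which takes the place of Soundararajan's Poisson formula \cite{So}. The dual series carries reciprocal zeta factors. Their zeros, together with $s_1-s_2$, supply the Weyl denominator in the dual variables. The argument therefore closes on itself with no logarithmic loss, and with no appeal to the large sieve.

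Cancelling poles with polynomial factors is a familiar device \cite{Y}. As is noted in \cite{SS}, its usual form costs many logarithms. We avoid that cost by dividing out the polynomial only at the end, when the shifts no longer need to be of size $1/\log X$.

\medskip
\noindent\textbf{Concluding remark.} The conjecture in \cite{DPP} asks for much more than is proved here. We do not continue the series past $\Re\delta=1$, we obtain no power saving, and the constant term of $P_K$ is absorbed by our error term. What remains is the range in which each of the four variables of summation has size about $\sqrt X$. Every functional equation sends this range to itself, and there we have only an upper bound of the correct order.

\section{Notation}

Fix a finite set $S$ of places of $K$ such that the ring $\mathcal O_S$ is principal. We require $S$ to contain the archimedean and dyadic places, and those at which the cusp forms under consideration ramify. In Sections 3--7, an \emph{ideal} is a non-zero ideal of $\mathcal O_S$, $|n|$ is its norm, and $p$ is a prime ideal. A superscript $S$ removes the Euler factors in $S$.

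For $t\in\R^k$ put $|t|=\sum|t_i|$ and $\br t=1+|t|$. For $N\in\R_{>0}^k$ put $N^s=\prod N_i^{s_i}$. A scalar added to a vector is added to each coordinate. The Mellin transform of $W$ is $\widetilde W$.

We use a large integer $\ell$, to be fixed in Section \ref{inflation}. The letter $c$ denotes an exponent which may change from line to line but \emph{does not depend on $\ell$}. We take $\ell$ large compared with all such exponents. Implied constants may depend on $K$, $S$, the cusp forms, $\ell$ and $\eps$.

\section{Preliminaries}

\subsection{Quadratic characters}
Let $\X$ be the group of idele class characters with $\chi^2=1$. Its elements are $\chi_x=\prod_v(x,\cdot)_v$, for $x\in K^\times/K^{\times2}$. We may choose $x$ to generate a square-free ideal $f_\chi$, which is the part of the conductor outside $S$. We regard $\chi$ as a function on ideals, vanishing on those not coprime to $f_\chi$.

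Let $V=\prod_{v\in S}K_v^\times/K_v^{\times2}$, with its non-degenerate Hilbert pairing $(\cdot,\cdot)_S$. The \emph{type} $[\chi_x]$ is the class of $x$ in $V$, and $\X_g$ is the set of characters of type $g$.

The group $U=\mathcal O_S^\times/\mathcal O_S^{\times2}$ injects into $V$. Indeed, $K$ has no unramified quadratic extension in which $S$ splits. By Hilbert reciprocity $U$ is isotropic. Since $|U|=2^{|S|}$ and $|V|=4^{|S|}$, it is its own annihilator.

The next lemma is a form of the reciprocity law that underlies double Dirichlet series over global fields (cf.\ \cite{FF}).

\begin{lem}\label{rec}--- For square-free ideals $f,n$ and $g\in V$,
\[
\sum_{\chi\in\X_g,\ f_\chi=f}\chi(n)=\frac1{|U|}\sum_{\psi\in\X,\ f_\psi=n}(g,[\psi])_S\,\psi(f).
\]
\end{lem}

\begin{proof}
Both sides vanish unless $f$ and $n$ are coprime. In that case choose generators $x,\nu$ of $f,n$. The characters $\psi$ are the $\chi_{\nu u}$ with $u\in U$. Hilbert reciprocity gives $\chi_{\nu u}(f)=(x,\nu u)_S\chi_x(n)$. The right side is therefore $\chi_x(n)|U|^{-1}\sum_u(gx,\nu u)_S$.

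If $gx\notin U$ this is zero, and the left side is an empty sum. Otherwise we may choose $x$ of type $g$, uniquely up to squares, and both sides equal $\chi_x(n)$.
\end{proof}

\subsection{$L$-functions}
A \emph{block} $\bb$ is either the pair $(1,1)$ of trivial characters, or a single cuspidal representation $\pi$ of $\mathrm{PGL}_2(\mathbb A_K)$. A \emph{datum} is a concatenation $\sigma=(\bb',\bb'')=(\sigma_1,\dots,\sigma_r)$ of two blocks. Thus $2\le r\le4$, and the degrees $d_i$ of the $\sigma_i$ add up to $4$. Put
\[
\Delta_\pi=1,\qquad \Delta_{(1,1)}(s_1,s_2)=s_1s_2(s_1^2-s_2^2)(s_1^2-\tfrac14)(s_2^2-\tfrac14),
\]
and let $\Delta_\sigma=\Delta_{\bb'}\Delta_{\bb''}$, each factor in its own variables. For a block or a datum $\sigma$, let
\[
L_\sigma(s,\chi)=\prod_iL^S(\tfrac12+s_i,\sigma_i\otimes\chi)=\prod_p\prod_j(1-\chi(p)z_j)^{-1}=\sum_nh_n(s)\chi(n).
\]
Here the $z_j$ are the numbers $\alpha|p|^{-1/2-s_i}$, with $\alpha$ a Satake parameter of $\sigma_i$ at $p$. We write $L_\sigma^{(m)}$ when the Euler factors at $p\mid m$ are removed.

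For a datum we also put
\[
E_p=\sum_{k\ \mathrm{even}}h_{p^k}(s),\qquad O_p=\sum_{k\ \mathrm{odd}}h_{p^k}(s),
\]
\[
\ZZ(s)=\prod_p\prod_{j\le k}(1-z_jz_k)^{-1}=\prod_iL^S(1+2s_i,\mathrm{Sym}^2\sigma_i)\prod_{i<k}L^S(1+s_i+s_k,\sigma_i\times\sigma_k).
\]
We shall use the following known facts.

\medskip
\noindent(F1) The exponent $7/64$ towards the Ramanujan conjecture holds at every place \cite{BB}. In particular $|\alpha|\le|p|^{7/64}$.

\medskip
\noindent(F2) For $\chi\in\X_g$, the completed function
\[
\Lambda_i(s,\chi)=G_i(s)\,|f_\chi|^{d_is/2}L^S(\tfrac12+s,\sigma_i\otimes\chi)
\]
satisfies $\Lambda_i(s,\chi)=\epsilon_i\Lambda_i(-s,\chi)$. Here $G_i=G_{\sigma_i,g}$ is an exponential times the product of the local factors in $S$. We normalize it by a constant so that $\Lambda_i(0,\chi)=L(\frac12,\sigma_i\otimes\chi)$.

The sign $\epsilon_i$ is $1$ if $\sigma_i=1$. In general it depends only on $\sigma_i$ and $g$, because the local root number of $\pi\otimes\chi$ at $v\notin S$ is $\chi_v(-1)$.

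The function $G_i$ is holomorphic for $\Re s>-1/4$, and for $\Re s>-1/2$ if $\sigma_i=1$. In closed vertical strips there, $G_i(s)$ is bounded and $G_i(s)/G_i(-s)$ grows polynomially. The function $\Delta_\bb L_\bb(s,\chi)$ is entire, even for $\chi=1$, and is real for real $s$. By the convexity bound it is $O(|f_\chi|\br{\Im s}^c)$ for $0\le\Re s_i\le6$.

\medskip
\noindent(F3) Each factor $R(1+z)$ of $\ZZ$ is holomorphic and of polynomial growth in $\Re z\ge-1/4$, except perhaps for a simple pole at $z=0$; see \cite{GJ}. The poles of $\ZZ$ arising in this way lie on $s_i=0$ when $\sigma_i=1$, and on $s_i+s_k=0$ when $\sigma_i\simeq\sigma_k$.

Moreover, $1/R(1+z)$ and each of its derivatives grow at most polynomially on $\Re z\ge0$. On and very near the imaginary axis, this follows from Brumley's polynomial lower bound for Rankin--Selberg $L$-functions on the $1$-line \cite{Br}. Further to the right, use
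\[
|L^S(x+it,\sigma_i\times\sigma_k)|^2\,L^S(x,\sigma_i\times\sigma_i)\,L^S(x,\sigma_k\times\sigma_k)\ge1\qquad(x>1).
\]
For the symmetric square, use $L^S(s,\pi\times\pi)=\zeta_K^S(s)L^S(s,\mathrm{Sym}^2\pi)$.

\subsection{Test functions}
For a block or a datum $\sigma$ with $k$ variables, define
\[
T_\sigma(\chi,H,N)=\int_{\R^k}(\Delta_\sigma L_\sigma)(iu,\chi)\,N^{iu}H(u)\,du .
\]
Define $T_\sigma^{(m)}$ in the same way, using $L_\sigma^{(m)}$. Let $\varphi_t(u)=\exp(-\sum(u_i-t_i)^2)$. Let $\HH(t)$ be the set of smooth $H$ whose partial derivatives of order at most $5$ are bounded by $\br{u-t}^{-\ell-5}$.

Fix $Y\ge1$ for the moment, and put $\omega(X)=\max(1,X/Y)^2$. For a block $\bb$, set
\begin{equation}\label{defB}
\B_\bb=\sup_{X\ge1,\,N,\,t}\ \frac1{X\omega(X)\br t^\ell}\sum_{\chi\in\X,\ |f_\chi|\le X}|T_\bb(\chi,\varphi_t,N)|^2 .
\end{equation}
By (F2) we have $\B_\bb\ll Y^2$, so $\B_\bb$ is finite. This is the only purpose of $\omega$, and no implied constant below depends on $Y$.

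\begin{lem}\label{test}--- Let $H_\chi\in\HH(t)$ depend arbitrarily on $\chi$. For a block $\bb$, and for a datum $\sigma=(\bb',\bb'')$, we have
\begin{align*}
\sum_{|f_\chi|\le X}|T_\bb(\chi,H_\chi,N)|^2&\ll\B_\bb\,X\omega(X)\br t^\ell,\\
\sum_{|f_\chi|\le X}|T_\sigma(\chi,H_\chi,N)|&\ll(\B_{\bb'}\B_{\bb''})^{1/2}X\omega(X)\br t^\ell .
\end{align*}
\end{lem}

\begin{proof}
The integral $\int\varphi_\tau(u)^2d\tau$ is a positive constant. Applying Fourier inversion to $H_\chi\varphi_\tau$, we can therefore write
\[
H_\chi(u)=\iint b_\chi(y,\tau)\,e^{iy\cdot u}\varphi_\tau(u)\,dy\,d\tau .
\]
Integration by parts gives $b_\chi(y,\tau)\ll\br y^{-5}\br{\tau-t}^{-\ell-5}$, uniformly in $\chi$. Hence
\[
|T(\chi,H_\chi,N)|\ll\iint\br y^{-5}\br{\tau-t}^{-\ell-5}\,|T(\chi,\varphi_\tau,Ne^y)|\,dy\,d\tau .
\]
There are at most four variables, and $\br\tau\le\br t\br{\tau-t}$. So the first bound follows from Minkowski's inequality. For a datum, $T_\sigma(\chi,\varphi_\tau,Ne^y)$ is the product of the corresponding integrals for the two blocks. The second bound then follows from Cauchy's inequality.
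\end{proof}

\section{A functional equation}

Fix a datum $\sigma$, and drop it from the notation. For a type $g$ and an ideal $a$, consider
\[
Z_g(s,w;a)=\sum_{\chi\in\X_g}\sum_m\frac{L^{(am)}(s,\chi)}{|f_\chi m^2|^{w}} .
\]
The sum over $m$ supplies the imprimitive characters. At a prime $p$, write
\[
q=|p|,\qquad \xi=q^{w-1},\qquad \eta=q^{w-1/2}.
\]
For $p\nmid a$, put
\[
A_p=E_p-\frac{E_p-1}q,\qquad B_p=E_p-\frac{E_p-1}{\eta^2},\qquad C_p=(1-\xi^2)\frac{O_p}\eta .
\]
For $p\mid a$, put $A_p=B_p=1$ and $C_p=0$. Finally, let
\[
D_\chi(s,w)=\prod_{p\mid f_\chi}B_p\prod_{p\nmid f_\chi}(A_p+\chi(p)C_p),\qquad \kappa=|U|^{-1}\operatorname*{Res}_{w=1}\zeta_K^S(w).
\]

\begin{prop}\label{FE}--- Let $\Re s_i=5$. Then $Z_g(s,w;a)$ continues meromorphically to $-3\le\Re w\le2$, with polynomial growth. Its only possible pole is a simple one at $w=1$, with residue $\kappa\prod_{p\nmid a}A_p$. On $\Re w=-3$,
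\begin{equation}\label{dual}
Z_g(s,w;a)=\zeta_K^S(2-2w)\sum_{\chi\in\X}\Gamma_{g[\chi]}(w)\,|f_\chi|^{w-1}D_\chi(s,w).
\end{equation}
The finitely many functions $\Gamma_{g'}$, $g'\in V$, are holomorphic for $\Re w<1$ and grow polynomially in vertical strips.
\end{prop}

\begin{proof}
Write $n=n_0n_1^2$ with $n_0$ square-free. By Lemma \ref{rec},
\[
Z_g(s,w;a)=\frac1{|U|}\sum_{(n,a)=1}h_n(s)\sum_{f_\psi=n_0}(g,[\psi])_S\,L^S(w,\psi)\prod_{p\mid n}(1-\psi(p)q^{-w}).
\]
We have $h_n(s)\ll|n|^{-5}$. In the strip, away from $w=1$, the remaining factors are $O(|n|^{7/2+\eps}\br{\Im w}^c)$. This gives the continuation. The pole comes from $\psi=1$, and has the stated residue.

By (F2), for $\psi$ of type $b$,
\[
L^S(w,\psi)=\gamma_b(w)|f_\psi|^{1/2-w}L^S(1-w,\psi),\qquad \gamma_b(w)=\frac{G_{1,b}(\frac12-w)}{G_{1,b}(w-\frac12)} .
\]
Insert this on $\Re w=-3$, and sum over $n$ with $\psi$ fixed. The result is $\gamma_b(w)$ times an Euler product. Its factor at $p\mid f_\psi$ is $O_p/\eta=C_p/(1-\xi^2)$. Its factor at $p\nmid f_\psi$ is
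\[
\frac{1+(E_p-1)(1-\psi(p)q^{-w})}{1-\psi(p)\xi}=\frac{A_p+\psi(p)\xi B_p}{1-\xi^2}.
\]
When $p\mid a$, these formulas are to be read with $E_p=1$ and $O_p=0$. The Euler product therefore equals
\[
\zeta_K^S(2-2w)\sum_{k\text{ square-free}}\psi(k)|k|^{w-1}\prod_{p\mid k}B_p\prod_{p\mid f_\psi}C_p\prod_{p\nmid kf_\psi}A_p .
\]
On these lines $A_p-1$, $\xi B_p$ and $C_p$ are all $O(q^{-3/2})$. So the sum over $\psi$ and $k$ converges absolutely.

Now apply Lemma \ref{rec} to the sum over $\psi\in\X_b$ with $f_\psi$ given. It becomes a sum over $\chi$ with $f_\chi=k$. Summing over $f_\psi$, we obtain \eqref{dual} with $\Gamma_{g'}(w)=|U|^{-2}\sum_{b\in V}(g',b)_S\gamma_b(w)$.
\end{proof}

The dual variables are $s'=s+w-\frac12$. This is the reflection at the central vertex of the Dynkin diagram.

\begin{lem}\label{euler}---
\begin{enumerate}
\item We have $D_\chi=\ZZ(s')^{-1}L(s',\chi)\,\Omega_\chi$. The function $\Omega_\chi$ is holomorphic and $O(|a|^\eps)$, uniformly in $\chi$, for $\Re s_i'\ge-0.05$ and $\Re w\le0.25$.
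\item We have $D_1=\ZZ(s)L(s',1)\,\Omega^*$. The function $\Omega^*$ is holomorphic and $O(|a|^\eps)$ for $\Re s_i\ge-0.01$, $\Re(s_i+w)\ge0.69$ and $\Re w\le0.7$.
\item The function $\ZZ(s)^{-1}\prod_{p\nmid a}A_p$ is holomorphic and $O(|a|^\eps)$ for $\Re s_i\ge-0.05$.
\end{enumerate}
\end{lem}

\begin{proof}
In each case the Euler factors at $p\mid a$ are holomorphic and bounded, so they contribute $O(|a|^\eps)$. It suffices to show that the other factors are $1+O(q^{-1.02})$. We write $\equiv$ for equality up to $O(q^{-1.02})$. Put $z_j'=z_j/\eta$. Let $h_k$ and $h_k'$ be the complete symmetric polynomials of degree $k$ in the $z_j$ and the $z_j'$.

In 1, we have $|z_j'|\le q^{-0.34}$, $|\eta|^2\le q^{-1/2}$ and $|\xi|^2\le q^{-3/2}$. Thus $A_p\equiv1$, $B_p\equiv1-h_2'$ and $C_p\equiv h_1'$. For either sign,
\[
(1\pm h_1')\prod_j(1\mp z_j')\equiv1-h_2' .
\]
The Euler factor of $\ZZ(s')$ is $\equiv1+h_2'$, and the claim follows.

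In 2, we have $|z_j|\le q^{-0.38}$, $|z_j'|\le q^{-0.58}$ and $|\xi|^2\le q^{-0.6}$. Hence $A_p+C_p\equiv1+h_2+h_1'$. The same is true of the Euler factor of $\ZZ(s)L(s',1)$.

In 3, we have $|z_j|\le q^{-0.34}$ and $A_p\equiv1+h_2$.
\end{proof}

\section{Residues}

Let $t\in\R^r$. Let $\Psi(s,w)$ be holomorphic on the tube $-\frac15\le\Re s_i\le6$, $|\Re w|\le4$, and suppose that there
\begin{equation}\label{decay}
|\Psi(s,w)|\le\br{\Im s-t}^{-2\ell}\br{\Im w}^{-2\ell}.
\end{equation}
Take $X\ge1$, $M>0$ and $y\in\R^r_{\ge0}$. Put
\[
N_i=X^{d_i/2}e^{-y_i},\qquad Q=\prod_iN_i=X^2e^{-|y|}.
\]
We study the integral
\begin{equation}\label{defI}
I(a)=\frac1{(2\pi i)^{r+1}}\int_{\Re s_i=5}\int_{\Re w=2}\Delta(s)\Psi(s,w)N^sM^wZ_g(s,w;a)\,dw\,ds .
\end{equation}
Move $w$ to $\Re w=-3$ and insert \eqref{dual}. This gives $I(a)=I_0(a)+I_1(a)+I_2(a)$. The first term is the residue
\begin{equation}\label{I0}
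I_0(a)=\frac{\kappa M}{(2\pi i)^r}\int_{\Re s_i=5}\Delta(s)\Psi(s,1)N^s\prod_{p\nmid a}A_p\;ds .
\end{equation}
The term $I_1$ is the contribution of $\chi=1$ in \eqref{dual}, and $I_2$ is that of all $\chi\ne1$.

\begin{prop}\label{res}---
\begin{enumerate}
\item We have $I_2(a)\ll|a|^\eps Q^{1/2}(\B_{\bb'}\B_{\bb''})^{1/2}\,\omega(Q/M)\br t^{\ell+c}$.
\item If $\bb'=\bb''$ and $M\ge X$, then $I_0(1)+I_1(1)\ll M\br t^c$.
\item Suppose that $t=0$, that $M=X/|a|^2$, and that $\Delta\Psi$ vanishes on every hyperplane $s_i=s_k$ with $i\ne k$. Then $I_1(a)\ll X|a|^{-1+\eps}e^{-|y|/100}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The non-trivial characters.} Use $(s',w)$ as variables, and split the sum into dyadic ranges $X'/2<|f_\chi|\le X'$. By Lemma \ref{euler} and (F3), we may move $s'$ to the imaginary axis. If $X'\le Q/M$, we then move $w$ to $\Re w=\frac14$. Otherwise we keep $\Re w=-3$. No poles are crossed.

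We have $N^s=N^{s'}Q^{1/2-w}$. So, for fixed $w$, the integral over $s'=iu$ is a multiple of $T_\sigma(\chi,H_\chi,N)$, where
\[
H_\chi(u)=\frac{\Delta(s)}{\Delta(s')\ZZ(s')}\,\Psi(s,w)\,\Omega_\chi .
\]
The essential point is that this quotient is smooth. For a block $(1,1)$, the factor $s_1'-s_2'$ equals $s_1-s_2$, which divides $\Delta(s)$. The zeros of $s_1's_2'(s_1'+s_2')$ are cancelled by the poles of
\[
\zeta_K^S(1+2s_1')\,\zeta_K^S(1+2s_2')\,\zeta_K^S(1+s_1'+s_2'),
\]
which is part of $\ZZ(s')$. The factors $s_i'^2-\frac14$ do not vanish on the imaginary axis.

By (F3), \eqref{decay} and Cauchy's estimates, $H_\chi$ is therefore
\[
O\big(|a|^\eps\br t^c\br{\Im w}^{c-2\ell}\big)\quad\text{times an element of }\HH(t+\Im w).
\]
Apply Lemma \ref{test} and integrate over $w$. The dyadic range contributes
\[
\ll|a|^\eps Q^{1/2}\Big(\frac{X'}{Q/M}\Big)^{\Re w}(\B_{\bb'}\B_{\bb''})^{1/2}\,\omega(X')\br t^{\ell+c}.
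\]
Since $\omega(X')\le\omega(Q/M)\max(1,X'M/Q)^2$, the sum over $X'$ converges geometrically in both directions. This proves 1.

\medskip
\emph{A simple pole.} We shall use the following observation twice. Let $F(s_i,s_k)$ be holomorphic for $|\Re s_i|,|\Re s_k|\le0.01$, with an integrable majorant on vertical lines. Then
\begin{equation}\label{simple}
\iint_{\Re s_i=\Re s_k=0.01}F(s_i,s_k)\,\frac{N_i^{s_i}N_k^{s_k}}{s_i+s_k}\,ds_i\,ds_k
\end{equation}
is bounded in terms of $F$ alone, uniformly in $N_i$ and $N_k$. To see this, move $s_i$ to the imaginary axis. If $N_k\le1$, estimate trivially. If $N_k>1$, move $s_k$ to $\Re s_k=-0.01$; in the residue at $s_k=-s_i$ we have $|N_i^{s_i}N_k^{s_k}|=1$. In our applications \eqref{decay} makes all of these integrals $O(\br t^c)$.

\medskip
\emph{The residue at $w=1$.} Let $\bb'=\bb''$, and use part 3 of Lemma \ref{euler}. If the block is cuspidal, the only pole of $\Delta\ZZ$ near the imaginary axis is on $s_1+s_2=0$. If the block is $(1,1)$, then $\Delta\ZZ$ is a holomorphic function of polynomial growth times
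\[
\frac{(s_1-s_2)(s_3-s_4)}{\prod_{i\le2<k}(s_i+s_k)}=\frac1{(s_1+s_3)(s_2+s_4)}-\frac1{(s_1+s_4)(s_2+s_3)} .
\]
In each term the two denominators involve disjoint pairs of variables. Applying \eqref{simple} to each pair, we get $I_0(1)\ll M\br t^c$.

\medskip
\emph{The trivial character.} By part 2 of Lemma \ref{euler}, the integrand of $I_1(a)$ is
\[
\Delta(s)\Psi(s,w)N^sM^w\,\zeta_K^S(2-2w)\,\Gamma_g(w)\,\ZZ(s)\,\Omega^*\prod_iL^S(s_i+w,\sigma_i).
\]
Keeping $\Re s_i=5$, move $w$ to $\Re w=0.7$. We cross at most a simple pole, at $w=\frac12$. In its residue, the poles at $s_i=\frac12$ are cancelled by $\Delta$. We may therefore move to $\Re s_i=0.2$, and this residue is
\begin{equation}\label{b1}
\ll|a|^\eps M^{1/2}Q^{1/5}\br t^c .
\end{equation}

On $\Re w=0.7$, move the $s_i$ one at a time to $\Re s_i=0.01$. We meet a pole at $s_i=1-w$ whenever $\sigma_i=1$. This produces a sum of terms, indexed by the set $J$ of variables in which a residue is taken. If $\Delta\Psi$ vanishes on $s_i=s_k$, then taking the residue in $s_i$ removes the pole in $s_k$. Thus $J$ contains at most one variable from each block. Under the hypothesis of 3, we have $|J|\le1$.

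A term with $|J|\le1$ is
\begin{equation}\label{b2}
\ll|a|^\eps M^{0.7}X^{0.15}Q^{0.01}\br t^c .
\end{equation}
The bounds \eqref{b1} and \eqref{b2} prove 3. When $a=1$ and $M\ge X$, both are $O(M\br t^c)$.

It remains to treat $|J|=2$ in part 2. Then both blocks are $(1,1)$, and we may suppose that $J=\{1,3\}$. We have
\[
|M^wN_1^{s_1}N_3^{s_3}|\le M^{0.7}X^{0.3}\le M .
\]
For $|\Re s_2|,|\Re s_4|\le0.01$, the only singularity of the integrand is a simple pole on $s_2+s_4=0$. By \eqref{simple}, this term is also $O(M\br t^c)$.
\end{proof}

\section{Inflation}\label{inflation}

\begin{thm}\label{LB}--- If $\ell$ is large enough, then $\B_\bb\ll1$, uniformly in $Y$.
\end{thm}

\begin{proof}
Write $T=T_\bb$ and $\B=\B_\bb$. Let $X\ge1$. In this proof $\sum_\chi$ runs over $X/2<|f_\chi|\le X$, unless stated otherwise. Let $P$ be a parameter, large enough that there are $\gg P/\log P$ primes with $P\le|p|\le2P$.

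\medskip
\emph{Step 1: short sums.} Suppose that $N_i\le X^{d_i/2}$ for all $i$. Let $H(s)$ be holomorphic for $-\frac15\le\Re s_i\le6$, and bounded there by $\br{\Im s-t}^{-2\ell}$. We also write $H$ for the function $u\mapsto H(iu)$. We claim that
\begin{equation}\label{step}
\sum_\chi|T(\chi,H,N)|^2\ll X\omega(X)\br t^c\big(P^2+P^{-2/3}\B\br t^\ell\big).
\end{equation}

Let $P\le|p|\le2P$. Then
\[
T(\chi,H,N)=T^{(p)}(\chi,H,N)+T(\chi,H_\chi,N),\qquad H_\chi=H\cdot\Big(1-\prod_j(1-\chi(p)z_j)\Big).
\]
By (F1), $H_\chi$ is $O(P^{-1/3})$ times an element of $\HH(t)$. By Lemma \ref{test}, the second term contributes $O(P^{-2/3}\B X\omega(X)\br t^\ell)$ to \eqref{step}.

We average the first term over $p$. Put $M=XP^2$ and $W(x)=\exp(-\log^2x)$. The ratios $|f_\chi p^2|/M$ lie in $[\frac12,4]$. By positivity, the average is
\begin{equation}\label{infl}
\ll\frac{\log P}P\sum_{g\in V}\ \sum_{\chi\in\X_g}\sum_mW\Big(\frac{|f_\chi m^2|}M\Big)\,|T^{(m)}(\chi,H,N)|^2,
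\end{equation}
where now $\chi$ and $m$ are unrestricted.

The complex conjugate of $T^{(m)}(\chi,H,N)$ is $T^{(m)}(\chi,H^*,N)$, with $H^*(s)=\overline{H(\bar s)}$. Move both integrals to $\Re s_i=5$, and apply Mellin inversion to $W$. For each $g$, the inner double sum in \eqref{infl} becomes a constant times the integral $I(1)$ of \eqref{defI}. The datum is $(\bb,\bb)$, the lengths are $(N,N)$, the frequency is $(t,-t)$, and
\[
\Psi=e^{w^2/4}\,H\otimes H^* .
\]
This function satisfies \eqref{decay} up to a constant. Also $Q\le X^2$ and $Q/M\le X$. By parts 1 and 2 of Proposition \ref{res}, the expression \eqref{infl} is
\[
\ll\frac{\log P}P\big(XP^2\br t^c+X\B\,\omega(X)\br t^{\ell+c}\big).
\]
This proves \eqref{step}.

\medskip
\emph{Step 2: arbitrary lengths.} Let $N$ be arbitrary, and let $J$ be the set of $i$ with $N_i>X^{d_i/2}$. Apply (F2) in these variables. As $\Delta_\bb$ is even or odd in each variable, we obtain
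\[
T(\chi,\varphi_t,N)=\pm T(\chi,H,N^\chi),\qquad H(s)=\exp\Big(\sum_i(s_i-it_i^*)^2\Big)\prod_{i\in J}\frac{G_i(s_i)}{G_i(-s_i)} .
\]
Here $t_i^*=-t_i$ and $N_i^\chi=|f_\chi|^{d_i}/N_i$ for $i\in J$. The other coordinates are unchanged.

The function $H$ depends only on the type of $\chi$. For $i\in J$, the number $N_i^\chi$ lies in the interval $[X^{d_i}/4N_i,\,X^{d_i}/N_i]$, which is independent of $\chi$ and lies below $X^{d_i/2}$. Apply the fundamental theorem of calculus in the logarithm of each of these lengths. This gives
\[
|T(\chi,H,N^\chi)|^2\ll\sum_{J'\subset J}\int\Big|T\Big(\chi,H\prod_{i\in J'}s_i,\nu\Big)\Big|^2\prod_{i\in J}\frac{d\nu_i}{\nu_i},
\]
where the $\nu_i$ with $i\in J$ run over those intervals, and $\nu_i=N_i$ otherwise.

Each test function on the right is $O(\br t^c)$ times one allowed in Step 1, with $t^*$ in place of $t$. Hence \eqref{step} holds for $T(\chi,\varphi_t,N)$ and all $N$, with some exponent $c=c_1$ independent of $\ell$.

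\medskip
\emph{Step 3: conclusion.} Take $\ell\ge4c_1$ and $P=P_0\br t^{3c_1/2}$, with $P_0$ large. Sum over dyadic ranges, and take the supremum in \eqref{defB}. We get
\[
\B\le C\big(P_0^2+P_0^{-2/3}\B\big),
\]
with $C$ independent of $P_0$ and $Y$. Choose $P_0$ so that $CP_0^{-2/3}\le\frac12$. Since $\B$ is finite, it follows that $\B\le2CP_0^2$.
\end{proof}

We now fix $\ell$ and let $Y\to\infty$. From here on, Lemma \ref{test} and Proposition \ref{res} hold with $\B$ and $\omega$ replaced by $1$.

\section{Comparison}

Fix a datum $\sigma$ and a type $g$. Let $\Theta\ge1$, and let $W$ be a smooth function supported in $[\frac12,3]$, with $|W^{(j)}|\le\Theta^j$ for $0\le j\le2\ell$. For $X\ge4$, the shifted moment is the entire function
\[
\mathcal M(s)=\sum_{\chi\in\X_g}W\Big(\frac{|f_\chi|}X\Big)\prod_{i=1}^r\Lambda_i(s_i,\chi).
\]
We compare it with the prediction of \cite{CFKRS}. Put $\lambda(s)=\frac12\sum d_is_i$, and
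\[
\mathcal A(s)=\frac\kappa{\zeta_K^S(2)}\prod_iG_i(s_i)\prod_p\Big(1+\frac{|p|}{|p|+1}(E_p-1)\Big),
\qquad
\mathcal D(s)=\widetilde W(1+\lambda(s))X^{1+\lambda(s)}\mathcal A(s).
\]
As in part 3 of Lemma \ref{euler}, the Euler product is $\ZZ(s)$ times a bounded holomorphic function on $\Re s_i\ge-0.05$. The prediction is
\[
\mathcal R(s)=\sum_{\iota\in\{\pm1\}^r}\Big(\prod_{\iota_i=-1}\epsilon_i\Big)\,\mathcal D(\iota_1s_1,\dots,\iota_rs_r).
\]

The function $\mathcal R$ is holomorphic for $|\Re s_i|<0.05$. Indeed, its possible poles are simple. They lie on $s_i=0$ with $\sigma_i=1$, or on $s_i=\pm s_k$ with $\sigma_i\simeq\sigma_k$. In each case $\mathcal R$ is invariant under the reflection in that hyperplane, so the pole is absent.

\begin{thm}\label{main}--- Let $\nu=4$, $11$ or $20$ according as $r=2$, $3$ or $4$. There is a constant $c_0>0$ such that
\[
\mathcal M(s)=\mathcal R(s)+O\big(X(\log2\Theta)^\nu\big)
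\]
for all complex shifts with $|s_i|\le c_0/\log2\Theta$.
\end{thm}

\begin{proof}
Put
\[
\Phi(s)=\Delta(s)\,e^{\sum s_i^2}\prod_{i\in\bb',\,k\in\bb''}(s_i^2-s_k^2),
\]
where $i$ and $k$ run over the variables of the two blocks. Then $\Phi\ZZ$ is holomorphic for $\Re s_i\ge-0.05$. For $y\in\R^r$ and a function $F$, write
\[
F^\vee(y)=\frac1{(2\pi i)^r}\int_{\Re s_i=0}\Phi(s)F(s)e^{-y\cdot s}\,ds .
\]
We shall prove that
\begin{equation}\label{key}
(\mathcal M-\mathcal R)^\vee(y)\ll X\min\big(1,\ \Theta^{2\ell}e^{-|y|/200}\big).
\end{equation}
Changing the sign of a coordinate of $y$ does not change the absolute value of the left side. We may therefore assume that all $y_i\ge0$. Put $N_i=X^{d_i/2}e^{-y_i}$.

\medskip
\emph{The first bound.} For $\chi\in\X_g$ and an ideal $m$, let
\[
F(\chi,m)=W\Big(\frac{|f_\chi m^2|}X\Big)\frac1{(2\pi i)^r}\int_{\Re s_i=0}\Phi(s)\prod_iG_i(s_i)\Big(\frac{|f_\chi m^2|}X\Big)^{\lambda(s)}L^{(m)}(s,\chi)N^s\,ds .
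\]
Then $\mathcal M^\vee(y)=\sum_\chi F(\chi,1)$. Absorbing the Euler factors at $p\mid m$ into the test function, we see that $F(\chi,m)=T_\sigma(\chi,H_\chi,N)$, where $H_\chi$ is $O(|m|^\eps)$ times an element of $\HH(0)$. By Lemma \ref{test},
\begin{equation}\label{tail}
\sum_\chi|F(\chi,m)|\ll X|m|^{-2+\eps}.
\end{equation}
In particular $\mathcal M^\vee(y)\ll X$. A trivial estimate gives $\mathcal R^\vee(y)\ll X$.

\medskip
\emph{The second bound.} Consider first a term of $\mathcal R$ in which some $\iota_i=-1$. Its contribution is $\pm\mathcal D^\vee(\iota y)$. Move to $\Re s_i=-0.05$ where $\iota_i=-1$, and to $\Re s_i=0.01$ elsewhere. Then $\Re\lambda(s)<0$, so this term is $O(Xe^{-|y|/100})$. It remains to compare $\mathcal M^\vee$ with $\mathcal D^\vee$.

Let $A=e^{|y|/4}$. By M\"obius inversion and \eqref{tail},
\[
\mathcal M^\vee(y)=\sum_{|a|\le A}\mu(a)\sum_\chi\sum_mF(\chi,am)+O(XA^{-1/2}).
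\]
By Mellin inversion, the inner double sum is the integral $I(a)$ of \eqref{defI}, with
\[
M=\frac X{|a|^2},\qquad t=0,\qquad \Psi(s,w)=\frac{\Phi(s)}{\Delta(s)}\,\widetilde W(w+\lambda(s))\prod_iG_i(s_i).
\]
This $\Psi$ satisfies \eqref{decay} up to a factor $O(\Theta^{2\ell})$. Also $\Delta\Psi$ vanishes on each hyperplane $s_i=s_k$. Parts 1 and 3 of Proposition \ref{res} give
\[
\sum_{|a|\le A}\big(|I_1(a)|+|I_2(a)|\big)\ll\Theta^{2\ell}XA^\eps\big(e^{-|y|/100}+Ae^{-|y|/2}\big)\ll\Theta^{2\ell}Xe^{-|y|/200}.
\]

In \eqref{I0} we may move to the imaginary axis, and so $I_0(a)\ll X|a|^{-2+\eps}$. The sum of $\mu(a)I_0(a)$ may thus be extended to all $a$, at a cost of $O(XA^{-1/2})$. On $\Re s_i=5$, with $A_p=E_p-(E_p-1)/|p|$, we have
\[
\sum_a\frac{\mu(a)}{|a|^2}\prod_{p\nmid a}A_p=\prod_p(A_p-|p|^{-2})=\frac1{\zeta_K^S(2)}\prod_p\Big(1+\frac{|p|}{|p|+1}(E_p-1)\Big).
\]
Hence $\sum_a\mu(a)I_0(a)=\mathcal D^\vee(y)$. This completes the proof of \eqref{key}.

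\medskip
\emph{Removing $\Phi$.} Let $\varrho=c_0/\log2\Theta$, with $c_0$ small. By Fourier inversion and \eqref{key}, for $|s_i|\le4\varrho$ we have
\[
\Phi(s)(\mathcal M-\mathcal R)(s)=\int_{\R^r}(\mathcal M-\mathcal R)^\vee(y)\,e^{y\cdot s}\,dy\ll X(\log2\Theta)^r .
\]
Near $0$, the function $\Phi$ is a unit times a product of $\nu-r$ linear forms, each of the shape $s_i$ or $s_i\pm s_k$. On the torus $|s_j|=j\varrho$ $(1\le j\le r)$, each of these forms has absolute value at least $\varrho$. The asserted bound therefore holds on that torus. By the maximum principle, it holds on the enclosed polydisc.
\end{proof}

\section{Applications}

Take $\sigma=(1,1,1,1)$ or $\sigma=(\pi,\pi)$. Let $\Pi(s)$ be $\prod_{i\le k}(s_i+s_k)$ in the first case, and $s_1+s_2$ in the second. Then $\mathcal F=\Pi\mathcal A$ is holomorphic at $0$, and $\mathcal F(0)>0$. We can write
\[
\mathcal R(s)=X\int_0^\infty W(x)R_g(s,\log xX)\,dx,\qquad
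R_g(s,L)=\sum_\iota\Big(\prod_{\iota_i=-1}\epsilon_i\Big)\frac{\mathcal F(\iota s)e^{\lambda(\iota s)L}}{\Pi(\iota s)} .
\]
Like $\mathcal R$, the function $R_g$ is holomorphic at $s=0$. Compare homogeneous parts. A Taylor coefficient of $R_g$ of degree $j$ is a polynomial in $L$ of degree at most $\deg\Pi+j$. The coefficient of $L^{\deg\Pi+j}$ is unchanged if $\mathcal F$ is replaced by the constant $\mathcal F(0)$.

\subsection{Proof of Theorem \ref{T1}}
Put $Q_g(L)=R_g(0,L)$. By the evaluation in \cite[\S1.5]{CFKRS}, its leading term is
\[
\mathcal F(0)\,L^{10}\prod_{j=1}^4\frac{j!}{(2j)!}.
\]
Theorem \ref{main} at $s=0$ gives
\begin{equation}\label{smooth}
\sum_{\chi\in\X_g}W\Big(\frac{|f_\chi|}X\Big)L(\tfrac12,\chi)^4=X\int_0^\infty W(x)Q_g(\log xX)\,dx+O\big(X(\log2\Theta)^{20}\big).
\end{equation}
On $\X_g$ we have $\mathrm N(\chi)=c_g|f_\chi|$, where $c_g$ is the norm of the part of the conductor in $S$. The smooth statement follows from \eqref{smooth} by a partition of unity, on summing over $g$.

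For the sharp cutoff, take $\Theta=(\log X)^{10}$. Choose admissible weights $W_-\le\mathbf 1_{(1,2]}\le W_+$ with $\int(W_+-W_-)\ll1/\Theta$. The two main terms in \eqref{smooth} differ by $O(X)$, and $L(\frac12,\chi)^4\ge0$. Summing over dyadic ranges and over $g$, we obtain the theorem with
\[
XP_K(\log X)=\sum_{g\in V}\int_0^{X/c_g}Q_g(\log x)\,dx .
\]

It remains to compute $\sum_g\mathcal F(0)/c_g$. For each finite place, of norm $q$, put
\[
E=\tfrac12\big((1-q^{-1/2})^{-4}+(1+q^{-1/2})^{-4}\big).
\]
Recall that $|U|=2^{|S|}$, and take out the factor $\rho_K^{11}$. What is left is a product over places.
\begin{itemize}
\item A prime outside $S$ contributes
\[
(1-q^{-2})(1-q^{-1})^{10}\Big(1+\frac q{q+1}(E-1)\Big)=(1-q^{-1})^{11}(E+q^{-1}).
\]
\item A finite place $v\in S$ contributes
\[
(1-q^{-1})^{11}\cdot\frac12\sum_{\chi_v^2=1}\frac{L_v(\frac12,\chi_v)^4}{\mathrm N(\chi_v)} .
\]
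By Serre's mass formula \cite{Se}, the sum of $1/\mathrm N(\chi_v)$ over the ramified quadratic characters is $2/q$. So this factor also equals $(1-q^{-1})^{11}(E+q^{-1})$.
\item A real place contributes $1$, and a complex place contributes $\frac12$.
\end{itemize}
This gives the stated leading coefficient.\qed

\subsection{Proof of Theorem \ref{T2}}
The root number $\epsilon$ is constant on each $\X_g$. If $\mathcal F$ is replaced by $\mathcal F(0)$, then $R_g$ becomes
\[
2\mathcal F(0)\bigg(\frac{\sinh((s_1+s_2)L)}{s_1+s_2}+\epsilon\,\frac{\sinh((s_1-s_2)L)}{s_1-s_2}\bigg).
\]
If $\epsilon=1$, then $R_g(0,L)$ is linear in $L$, with leading term $4\mathcal F(0)L$. Theorem \ref{main} evaluates $\mathcal M(0)$ with error $O(X(\log2\Theta)^4)$.

If $\epsilon=-1$, then $\Lambda_i(0,\chi)=0$, and so $\Lambda_i'(0,\chi)=L'(\frac12,\pi\otimes\chi)$. The coefficient of $s_1s_2$ in $R_g$ is a cubic in $L$, with leading term $\frac43\mathcal F(0)L^3$. By Cauchy's estimate, Theorem \ref{main} evaluates the coefficient of $s_1s_2$ in $\mathcal M$ with error $O(X(\log2\Theta)^6)$.

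In both cases the summands are non-negative. We remove the weight as before, and sum over the types with the given root number.\qed

\end{document}
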